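\documentclass[10pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\bd}{bd}

\begin{document}

\title{Clifford phases of three-dimensional stabilizer codes}
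\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify translation-invariant topological Pauli stabilizer codes on prime-dimensional qudits in three dimensions, fracton codes included, up to finite-depth Clifford circuits. The main step is a formula for the Witt class of a quantum cellular automaton that preserves a code.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and questions}

Haah \cite{Ha13} described a translation-invariant topological Pauli code on a lattice $G\simeq\mathbb{Z}^D$, with qudits of prime dimension $p$, as a submodule $L=L^\perp$ of a symplectic module over $\mathbb{F}_p[G]$. Two such codes are in the same \emph{Clifford phase} if, after enlarging the unit cell and adding ancillas, a translation-invariant Clifford circuit of finite depth carries one to the other. In two dimensions the phases are known.

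\begin{theorem}[Bomb\'in \cite{Bo} for qubits; Haah \cite{Ha21}]\label{2D}
For $D=2$, every such code is in the Clifford phase of a direct sum of toric codes.
\end{theorem}

Two things change when $D=3$. First, there are fracton codes, such as the cubic code \cite{Ha11}, with infinitely many types of excitations. Second, there are Clifford quantum cellular automata (QCA) that are not products of circuits and shifts \cite{HFH}. Let $\fC(D)$ be the group of translation-invariant Clifford QCA modulo Clifford circuits and shifts, where ancillas and larger unit cells are allowed. Let $W$ be the Witt group of nonsingular quadratic forms over $\mathbb{F}_p$. It has order $2$ if $p=2$ and order $4$ otherwise.

\begin{theorem}[Haah {\cite[Theorem 1.1]{Ha22}}]\label{QCA}
We have $\fC(3)\simeq W$ and $\fC(4)=0$.
\end{theorem}

The image of the trivial code under a QCA is called an \emph{invertible} code. The three-fermion Walker--Wang model is an example. Adding an invertible code does not change the excitations of a code, but it may change the phase. This leads to the following questions.

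\begin{ques}[Classification]\label{q1}
What are the Clifford phases in three dimensions? How many of them share the same excitations?
\end{ques}

\begin{ques}[Absorption]\label{q2}
For which codes $\cC$ and invertible codes $\mathcal{W}$ is $\cC\oplus\mathcal{W}$ in the phase of $\cC$? Equivalently, which classes in $\fC(3)$ contain a QCA preserving $\cC$?
\end{ques}

\begin{ques}[Dua--Kim--Cheng--Williamson \cite{DKCW}]\label{q3}
Can a circuit split off one toric code, possibly fermionic, for each independent fully mobile particle? Is a code with only such particles a sum of toric codes?
\end{ques}

\subsection{Main theorems and consequences}

The point-like excitations of a code form a module $M$ over $\mathbb{F}_p[G]$. Its maximal finite submodule $M_0$ consists of the fully mobile ones. Put $\tM=M/M_0$. We choose a basis $x,y,t$ of $G$ such that $M$ is finitely generated over $\mathbb{F}_p[t^{\pm1}]$. Exchange statistics then define a quadratic form $\theta:M\to\mathbb{F}_p$, with polar form $b$. We call $(M,\theta)$ the \emph{datum} of the code (Definition \ref{datum}).

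A \emph{fermion} is an element $m\in M_0$ with $\theta(m)\neq0$; fermions exist only for $p=2$. A \emph{virtual isomorphism} of data is a linear bijection that preserves $\theta$ and commutes with a subgroup of finite index in $G$. We write $\ind:\fC(3)\to W$ for the isomorphism constructed in Proposition \ref{index}.

Suppose there is no fermion, and let $f$ be a virtual automorphism of $(M,\theta)$. For $N$ sufficiently large and divisible, put $\tau=t^Nf$ and
\begin{equation}\label{defw}
w(f)=\Big[\ \tM/(\tau-1)\tM,\quad m\mapsto\theta(m)+\sum_{j>0}b(m,\tau^jm)\ \Big]\in W.
\end{equation}
We will see that this is well defined and independent of $N$.

\begin{theoremintro}[Theorem \ref{thmA}]
Let $\alpha$ be a QCA preserving a code without fermions, and let $f$ be its action on $M$. Then $\ind(\alpha)=w(f)$.
\end{theoremintro}

\begin{theoremintro}[Theorem \ref{thmB}]
A code with a fermion is preserved by a QCA of nonzero index.
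\end{theoremintro}

Define $\fA(M,\theta)=W$ if there is a fermion. Otherwise let $\fA(M,\theta)$ be the set of all classes $w(f)$. The next theorem answers Questions \ref{q1} and \ref{q2}.

\begin{theoremintro}[Theorem \ref{thmC}]
Every datum is virtually isomorphic to the datum of a code. The group $\fC(3)\simeq W$ acts transitively on the Clifford phases with a given datum, and the stabilizer of each phase is $\fA(M,\theta)$. Thus these phases form a principal homogeneous space under $W/\fA(M,\theta)$.
\end{theoremintro}

A \emph{planon} is a nonzero element of $\tM$ fixed by a subgroup of $G$ of rank two.

\begin{theoremintro}[Theorem \ref{thmD}]\mbox{}
\begin{enumerate}
\item A datum with a fermion or a planon belongs to exactly one Clifford phase.
\item A finite datum without fermions belongs to exactly $|W|$ phases. The datum of the cubic code belongs to exactly two.
\item For $p=2$ there is a module $M$, with no nonzero element fixed by a nontrivial translation, carrying forms $\theta_0,\theta_1$ such that $(M,\theta_0)$ belongs to two phases and $(M,\theta_1)$ to one.
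\end{enumerate}
\end{theoremintro}

\begin{remark}
(1) A Clifford circuit can therefore disentangle the three-fermion Walker--Wang model in the presence of the X-cube model, which has planons. It cannot do so in the presence of the cubic code or of bosonic toric codes.

(2) For Clifford circuits, the first part of Question \ref{q3} has a positive answer. The second has a positive answer when there is a fermion, and otherwise there is exactly one obstruction, a class in $W$ (Corollary \ref{mobile}).

(3) All circuits in this paper are Clifford circuits. We make no claim that different Clifford phases remain different under general unitary circuits.
\end{remark}

\subsection{Comparison with earlier work}

\begin{itemize}
\item For CSS codes, circuit equivalence has been related to homological data by Song \cite{So} and in \cite{CSS}, and decompositions into toric codes are given in \cite{HWSG,LiW}. Theorem C has no CSS hypothesis. In this generality the fusion rules do not determine the phase, and neither do fusion rules and statistics together.
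\item Invertible codes are studied in \cite{HFH,Ha21b,Ha22,GS}. For $M=0$, Theorem A recovers the result of \cite{HFH} that an invertible code determines the class of its QCA.
\item Fidkowski and Hastings \cite{FH} realized the three-fermion QCA as a phase depending on the flux loops of a gauge theory with fermions. This is the phenomenon behind Theorem B; our proof is different. To our knowledge, Question \ref{q2} has not been answered for general fracton codes.
\item Several tools are taken from the literature. The module $M$ is from \cite{Ha13,RY}; see also \cite{SWYBH}. The form $\theta$ is the junction invariant of Levin and Wen \cite{LW}. Fracton statistics, and codes twisted by them, appear in \cite{STSH}, and perfect forms on planons in \cite{WSBH}. Boundary algebras come from \cite{GNVW,Ha21b}, and untwisted compactifications of fracton codes are studied in \cite{DWHC}. The use of Schanuel's lemma in the appendix is in the spirit of \cite{So}.
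\end{itemize}

\subsection{Organization of the paper}

\begin{itemize}
\item Section 2 defines the datum and states a lifting result for isomorphisms of data.
\item Section 3 constructs the index and proves Theorem A, by compactifying the code along $t^N\alpha$.
\item Section 4 proves Theorem B, and Section 5 proves Theorems C and D.
\item The appendix proves the lifting result. It does not use Sections 3--5.
\end{itemize}

\subsection{Notation}

\begin{itemize}
\item Put $k=\mathbb{F}_p$ and $R=k[G]$, with augmentation ideal $I$. \emph{Coarse-graining} means replacing $G$ by its subgroup $G^n$ of $n$-th powers. Modules are finitely generated. Projective $R$-modules are free \cite{Sw}.
\item $X^*$ is the module of linear maps $\lambda:X\to k$ such that, for each $a\in X$, we have $\lambda(ga)=0$ for almost all $g\in G$. It is $\mathrm{Hom}_R(X,R)$ twisted by $g\mapsto g^{-1}$, and it is unchanged by coarse-graining. We write $E^i(X)$ for $\mathrm{Ext}^i_R(X,R)$ with the same twist. Duals are reflexive, of projective dimension at most $D-2$.
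\item A \emph{pairing} $X\times Y\to k$ is a bilinear map given by a homomorphism $X\to Y^*$. A \emph{form} is a pairing of a module with itself, and $\beta^{\top}$ is the transpose of $\beta$.
\item A \emph{Pauli module} is a free module $P$ with an alternating form $\omega$ inducing $P\simeq P^*$. It is \emph{standard} if $P=F\oplus F^*$ with $F=R^q$ and $\omega((a,\xi),(a',\xi'))=\xi(a')-\xi'(a)$. This is the group of Pauli operators modulo scalars. A \emph{QCA} is an isometry of a standard module onto itself.
\item From now on, a \emph{code} is a pair $(P,L)$, where $P$ is any Pauli module and $L=L^\perp$. It is a \emph{lattice code} if $P$ is standard; these are the codes discussed above. An \emph{ancilla} is a code $(F\oplus F^*,F)$. Two codes are \emph{stably isomorphic} if they become isomorphic after coarse-graining and adding ancillas. The same two operations are allowed when we say that a QCA preserves a code.
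\end{itemize}

\section{Excitations and their statistics}

Let $(P,L)$ be a code with $D\in\{2,3\}$.

\subsection{The excitation module}

The syndrome map $\partial a=\omega(a,\cdot)|_L$ defines $M$ by the exact sequence
\begin{equation}\label{seq}
0\to L\to P\xrightarrow{\ \partial\ }L^*\to M\to0 .
\end{equation}
Put $Q=\partial P$. For $D=3$ let $M_0$ be the maximal finite submodule of $M$. For $D=2$ we set $M_0=0$.

\begin{lemma}\label{basic}
We have $L\simeq Q^*$ and $M\simeq E^1(Q)$, and $M$ has codimension at least two. The module $E^1(L)\simeq E^2(Q)\simeq E^3(M)$ is the $k$-dual of $M_0$. In particular, $L$ is free if $M_0=0$.
\end{lemma}

\begin{proof}
Dualize $0\to L\to P\to Q\to0$ and use $L=L^\perp$. The module $Q$ is torsion-free, hence free in codimension one, which bounds the support of $E^1(Q)$. Since $L^*$ has projective dimension at most one, $E^2(Q)\simeq E^3(M)$. The rest is local duality.
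\end{proof}

For $D=3$, a \emph{frame} is a basis $x,y,t$ of $G$ such that $M$ is finitely generated over $A=k[t^{\pm1}]$. Frames exist. Indeed, the normalized curves in the support of $M$ have finitely many places at infinity. Each gives a nonzero homomorphism $v:G\to\mathbb{Z}$, and it suffices to have $v(t)\ne0$ for all of them. For $D=2$, a frame is any basis $x,y$, and $A=k$. Codes are always compared in a common frame, and $G^n$ is given the frame $x^n,y^n,t^n$.

\subsection{The quadratic form}

For a large integer $C$ let
\[
\Sigma_1=\{x^ay^{a'}t^j:\ 2|a'|\le a,\ |j|\le Ca\},
\]
omitting $t$ if $D=2$. Let $\Sigma_2$ be obtained by exchanging $x$ and $y$, and let $\Sigma_3=\Sigma_1^{-1}$. Let $R_i$ be the ring of formal series supported in a translate of $\Sigma_i$. It is a localization of a completion of $k[\Sigma_i]$, so it is flat over $R$. Translates of different cones meet in finite sets. Hence any pairing of $X$ and $Y$ extends termwise to $X\otimes R_i$ and $Y\otimes R_j$ for $i\ne j$.

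By Cayley--Hamilton, $M$ is killed by elements $g_1\in1+xA[x]$, $g_2\in1+yA[y]$ and $g_3\in1+x^{-1}A[x^{-1}]$. We take $C$ so large that $g_i$ is supported in $\Sigma_i$, and hence is a unit of $R_i$. Every $v\in L^*$ is then the syndrome of \emph{strings} $s_i\in P\otimes R_i$, for instance
\begin{equation}\label{thin}
s_i=g_i^{-1}a_i,\qquad\text{where } a_i\in P,\quad \partial a_i=g_iv .
\end{equation}
Define
\[
\theta(v)=\omega(s_1,s_2)+\omega(s_2,s_3)+\omega(s_3,s_1).
\]
By flatness, $s_1$ is unique up to some $\ell\in L\otimes R_1$, which changes the sum by $-v(\ell)+v(\ell)=0$. The same holds for $s_2$ and $s_3$. Adding one element of $P$ to all three strings also leaves the sum unchanged. So $\theta$ is a $G$-invariant quadratic form on $M$, unaffected by the choice of $C$ and by coarse-graining.

Put $b(m,m')=\theta(m+m')-\theta(m)-\theta(m')$. For $D=3$, the strings \eqref{thin} show that $b(m,t^jm')=0$ for almost all $j$. Hence $b(M_0,M)=0$. Thus $\theta$ is additive on $M_0$, and vanishes there if $p$ is odd.

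Let $M^\dagger$ be the space of linear maps $\lambda:M\to k$ such that, for each $m$, we have $\lambda(t^jm)=0$ for almost all $j$. For $D=2$ let $M^\dagger$ be the full $k$-dual.

\begin{definition}\label{datum}
A \emph{datum} is a module $M$, finitely generated over $A$, with a $G$-invariant quadratic form $\theta$ whose polar form induces an isomorphism $M/M_0\to M^\dagger$.
\end{definition}

For $D=2$, a datum up to coarse-graining is simply a nonsingular quadratic space over $k$. The following result is proved in the appendix.

\begin{prop}\label{lift}
\begin{enumerate}
\item The pair $(M,\theta)$ of a code is a datum. After coarse-graining, every datum comes from a code.
\item Every virtual isomorphism between the data of two codes is induced by a stable isomorphism.
\item Suppose $D=3$ and $M=M_0\oplus M_1$. After adding ancillas, and without coarse-graining, the code is a direct sum of two codes with excitation modules $M_0$ and $M_1$.
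\end{enumerate}
\end{prop}

\section{The index of a QCA preserving a code}

\subsection{Boundary modules}

Let $\fW(D)$ be the set of Pauli modules on a lattice of rank $D$, up to coarse-graining and adding standard modules. It is a group, because $(P,\omega)\oplus(P,-\omega)$ is standard by Lemma \ref{alg}(4).

Write $G=G_0\times\langle t\rangle$, where for the moment $G$ has rank $D\ge 3$. A standard module $P$ is the orthogonal sum of its layers, indexed by the powers of $t$. Let $P_+$ and $P_-$ be the sums of the nonnegative and of the negative layers. Let $\alpha$ be a QCA such that $\alpha^{\pm1}$ move supports by at most $r$ in each coordinate. For $N>r$ put
\[
\tau=t^N\alpha,\qquad B_\tau=P_+\cap\tau P_- .
\]
We have $t^{N+r}P_+\subset\tau P_+\subset tP_+$ and $P_+=B_\tau\perp\tau P_+$. So $B_\tau$ is an orthogonal summand of a finite sum of layers, and is a Pauli module for $G_0$. Iterating gives an orthogonal decomposition
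\begin{equation}\label{layers}
P=\bigoplus_{j\in\mathbb{Z}}\tau^jB_\tau .
\end{equation}
Thus $B_\tau$ is isometric to $P/(\tau-1)P$ with the form $\sum_j\omega(a,\tau^ja')$.

\begin{lemma}\label{bd}
The rule $\alpha\mapsto[B_\tau]$ defines a surjective homomorphism $\bd:\fC(D)\to\fW(D-1)$.
\end{lemma}

\begin{proof}
We have $B_{\tau\tau'}=B_\tau\perp\tau B_{\tau'}$, and $B_t$ is standard. So the class is additive and independent of $N$. It is unaffected by ancillas and coarse-graining, and it vanishes on shifts.

If $\alpha$ is a circuit, then $\alpha P_\pm=\alpha'P_\pm$, where $\alpha'$ consists of the gates within a bounded distance of the zeroth layer. For large $N$, the module $B_\tau$ is then the image of $N$ layers under $t^N\alpha'$, so it is standard.

Finally, let $B$ be a Pauli module for $G_0$. Use $(B,\omega)\oplus(B,-\omega)$ as a layer, and let $\alpha$ act by $t$ on the first summands and trivially on the second. Then $\bd(\alpha)=[B]$.
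\end{proof}

\begin{prop}\label{index}
\begin{enumerate}
\item Every code with $D=3$ is stably isomorphic to a lattice code.
\item There is an isomorphism $\kappa:W\to\fW(2)$ such that $[P]=\kappa([V])$ for every two-dimensional code $(P,L)$ with datum $V$.
\item The map $\ind=\kappa^{-1}\circ\bd:\fC(3)\to W$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Theorem \ref{QCA} and Lemma \ref{bd} give $\fW(3)=0$, which is (1).

By Proposition \ref{lift}, each nonsingular quadratic space $V$ is the datum of a two-dimensional code, whose class $[P]$ depends only on $V$. This class is additive in $V$. The datum of the toric code is a hyperbolic plane, so we obtain a homomorphism $\kappa$ on $W$. If $[P]=0$, then $V$ is the datum of a lattice code, and it is hyperbolic by Theorem \ref{2D}. Hence $\kappa$ is injective. Since $|\fW(2)|\le|\fC(3)|=|W|$, both $\kappa$ and $\bd$ are bijective.
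\end{proof}

\subsection{Proof of Theorem A}

\begin{theorem}\label{thmA}
Let $(P,L)$ be a three-dimensional lattice code without fermions. Let $\alpha$ be a QCA with $\alpha L=L$, inducing $f$ on $M$. For all large $N$, the quadratic space in \eqref{defw} is well defined and nonsingular, and its Witt class is $\ind(\alpha)$.
\end{theorem}

\begin{remark}
By Propositions \ref{lift} and \ref{index}(1), every virtual automorphism of a datum without fermions arises in this way after coarse-graining. So $w(f)$ is well defined in all cases.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\tau=t^N\alpha$, and write $\overline X=X/(\tau-1)X$. By \eqref{layers} and Proposition \ref{index}, $\ind(\alpha)$ is the class of the datum of any code on $\overline P$. We construct such a code from $L$.

\emph{Step 1: changing the translation group.} By \eqref{layers}, the pair $(P,L)$ is also a code for the group $G_\tau=G_0\times\langle\tau\rangle$. We claim that $L^*$, $M$ and $M_0$ are the same for $G$ and $G_\tau$.

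The modules $L\cap P_+$ and $L\cap P_-$ are finitely generated over $k[G_0][t]$ and $k[G_0][t^{-1}]$ respectively. So a linear map $L\to k$ lies in $L^*$ if and only if it has finite support on each $G_0$-orbit and kills $L\cap t^jP_+$ and $L\cap t^{-j}P_-$ for large $j$. The same criterion holds for $G_\tau$, with $\tau$ in place of $t$. The filtrations defined by $t$ and $\tau$ are cofinal, so $L^*$ and $M$ are unchanged.

For large $N$, the matrix of $\tau$ in a fixed $A$-basis of $\tM$ has entries in $tk[t]$. Then $\tau^j-1$ is injective on $\tM$ for all $j\ge1$. Hence $M_0$ is also the maximal finite $G_\tau$-submodule of $M$. We also obtain an exact sequence
\begin{equation}\label{s1}
0\to\overline{M_0}\to\overline M\to\tM/(\tau-1)\tM\to0 .
\end{equation}

\emph{Step 2: the compactified code.} In this step we work over $S=k[G_\tau]$. Since $Q$ is torsion-free, $\overline L$ embeds in $\overline P$. Applying $\mathrm{Hom}_S(L,\cdot)$ to $0\to S\xrightarrow{\tau-1}S\to k[G_0]\to0$ gives
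\[
0\to\overline{L^*}\to(\overline L)^*\to E^1(L)[\tau-1]\to0,
\]
where $[\tau-1]$ denotes the kernel of $\tau-1$. It follows that
\[
\overline L^{\perp}/\overline L=\ker\big(\overline Q\to\overline{L^*}\big)\simeq M[\tau-1],
\]
which is finite. A form on a finite module is zero, so $\overline L^\perp$ is isotropic. Thus $(\overline P,\overline L^\perp)$ is a code. Let $V$ be its datum. Lemma \ref{alg}(2) gives $(\overline L^\perp)^*=(\overline L)^*$, and so
\begin{equation}\label{s2}
0\to\overline M\to V\to E^1(L)[\tau-1]\to0
\end{equation}
is exact. By Lemma \ref{basic}, the last term has the same order as $\overline{M_0}$.

\emph{Step 3: statistics in the compactified code.} Assume $N>(4C+1)r$. Let $v\in L^*$, with the strings $s_i$ of \eqref{thin}. For fixed $a\in P$, the element $\tau^ja$ is supported within distance $r|j|+O(1)$ of $t^{Nj}$.

The string $s_1$ is a sum of terms $x^nt^ia_1$ with $|i|\le Cn$. Fix a basis element $e$ of $B_\tau$ and let $g\in G_0$. Such a term can pair nontrivially with $\tau^jge$ only if
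\[
(N-r)|j|\le Cn+O(1)\qquad\text{and}\qquad \mathrm{dist}(g,x^n)\le r|j|+O(1)\le n/4+O(1).
\]
So the termwise image of $s_1$ in $\overline P$ converges, and is supported in a translate of the two-dimensional cone $\Sigma_1$. Its syndrome is the image of $v$, because $\sum_j\omega(s_1,\tau^j\ell)=\sum_jv(\tau^j\ell)$ for $\ell\in L$. The same applies to $s_2$ and $s_3$.

Next expand $\sum_j\omega(s_i,\tau^js_{i+1})$ termwise, with indices modulo $3$. If the $n$-th term of $s_i$ and the $n'$-th term of $s_{i+1}$ contribute, then
\[
n,n'\le r|j|+O(1)\qquad\text{and}\qquad (N-r)|j|\le C(n+n')+O(1).
\]
This bounds $j$, $n$ and $n'$, so the sum is finite and may be rearranged. The $\tau^js_i$ are strings for $\tau^jv$. Grouping $j$ with $-j$, we find that the form of $V$ takes at $v$ the value
\begin{equation}\label{spin}
\sum_{j\in\mathbb{Z}}\sum_{i}\omega(s_i,\tau^js_{i+1})=\theta(v)+\sum_{j>0}b(v,\tau^jv).
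\end{equation}

\emph{Step 4: the Witt class.} We have $b(M_0,M)=0$, and $\theta(M_0)=0$ because there is no fermion. By \eqref{spin}, the subspace $U=\overline{M_0}$ of $V$ is totally singular and orthogonal to $\overline M$. Since $V$ is nonsingular, counting with \eqref{s2} gives $U^\perp=\overline M$. Therefore $V$ is Witt equivalent to the nonsingular space $U^\perp/U$. By \eqref{s1} and \eqref{spin}, this is the space in \eqref{defw}.
\end{proof}

\section{Codes with a fermion}

Only Step 4 above used the absence of fermions. A fermion can be bound to other excitations, which changes their statistics but not their braiding. We use this to produce a QCA of nonzero index.

\begin{theorem}\label{thmB}
A three-dimensional lattice code with a fermion is preserved by a QCA of nonzero index.
\end{theorem}

\begin{proof}
Here $p=2$. After coarse-graining, there is a lattice code $\cF$ whose datum is $k\psi$ with $\theta(\psi)=1$. Let $\mathcal S$ be a stack of two-dimensional toric codes, one in each layer. Its datum is $\bigoplus_jt^jH$, an orthogonal sum of hyperbolic planes $H=ke\oplus km$ with $\theta(e)=\theta(m)=0$.

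Let $\epsilon$ be the linear function on this datum with $\epsilon(t^je)=\epsilon(t^jm)=1$ for all $j$. Then
\[
M_1=\{v+\epsilon(v)\psi\}
\]
is a $G$-stable complement of $k\psi$ in the excitation module of $\cF\oplus\mathcal S$. As a quadratic space, $M_1$ is the orthogonal sum $\bigoplus_jt^jV$, where $V$ is the anisotropic plane over $\mathbb{F}_2$.

By Proposition \ref{lift}(3), after adding ancillas we have $\cF\oplus\mathcal S=\cC_0\oplus\cC_1$, where $\cC_0$ has datum $k\psi$ and $\cC_1$ has datum $M_1$. No coarse-graining was used in this splitting, so $t$ preserves both summands. Now coarse-grain and add ancillas so that both summands are lattice codes. Then $t$ induces QCA $\alpha_0$ and $\alpha_1$ preserving them. Their direct sum is conjugate to a shift, so $\ind(\alpha_0)+\ind(\alpha_1)=0$. By Theorem \ref{thmA}, for a suitable even $N$,
\[
\ind(\alpha_1)=w(t)=(N+1)[V]\ne0 .
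\]
Hence $\ind(\alpha_0)\neq0$.

Finally let $\cC$ be any lattice code with a fermion. By Lemma \ref{alg}(3), its datum has $k\psi$ as a direct summand after coarse-graining. By Proposition \ref{lift}, $\cC$ is stably isomorphic to $\cC_0\oplus\cC'$ for some code $\cC'$. A conjugate of $\alpha_0\oplus1$ then preserves $\cC$.
\end{proof}

\section{Classification of the phases}

\subsection{Proof of Theorem C}

\begin{theorem}\label{thmC}
Let $(M,\theta)$ be a datum with $D=3$. The Clifford phases whose datum is virtually isomorphic to $(M,\theta)$ form a nonempty set. The group $\fC(3)\simeq W$ acts transitively on this set, with stabilizer $\fA(M,\theta)$.
\end{theorem}

\begin{proof}
By Propositions \ref{lift}(1) and \ref{index}(1), there is a lattice code $\cC$ with this datum. A stable isomorphism between lattice codes is a QCA. So by Proposition \ref{lift}(2), every phase in question contains a code $\alpha\cC$.

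A shift $s$ does not change the phase: $s\oplus s^{-1}$ is a circuit, and we may let $s^{-1}$ act on ancillas, which it preserves. Hence the phase of $\alpha\cC$ depends only on $\ind(\alpha)$. If $\alpha\cC=u\,\cC$ for a circuit $u$, then $u^{-1}\alpha$ preserves $\cC$ and has index $\ind(\alpha)$. So the stabilizer is the set of indices of the QCA preserving $\cC$.

If there is a fermion, this set is $W\simeq\mathbb{Z}/2$ by Theorem \ref{thmB}. Otherwise it is contained in $\fA(M,\theta)$ by Theorem \ref{thmA}. Equality holds because every virtual automorphism lifts, by Proposition \ref{lift}(2).
\end{proof}

Let $\cT$ be the three-dimensional toric code. For $p=2$, let $\cF$ be a lattice code with datum $k\psi$, $\theta(\psi)=1$. By Theorem \ref{thmC} its phase is unique; it is that of the fermionic toric code of \cite{LW}.

\begin{cor}\label{mobile}
Let $\cC$ be a three-dimensional lattice code, and let $n=\dim_kM_0$.
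\begin{enumerate}
\item If there is no fermion, $\cC$ is in the phase of $\cT^{\oplus n}\oplus\cC'$. Otherwise it is in the phase of $\cF\oplus\cT^{\oplus(n-1)}\oplus\cC'$. In both cases $\cC'$ has no nonzero mobile excitation.
\item Suppose $M$ is finite. If there is a fermion, $\cC'$ can be omitted. If not, $\cC'$ is an invertible code whose class in $W$ is determined by $\cC$, and every class occurs.
\end{enumerate}
\end{cor}

\begin{proof}
After coarse-graining, $M_0$ is a direct summand of $M$ with trivial action, and $\theta$ is linear on it. So there is a code of the stated shape with the same datum as $\cC$. It differs from $\cC$ by a class in $\fC(3)$, which we represent by a QCA acting on ancillas of $\cC'$. This proves (1). If $M$ is finite and there is no fermion, then $\tM=0$ and $\fA(M,\theta)=0$. So (2) follows from Theorem \ref{thmC}.
\end{proof}

\subsection{Proof of Theorem D}

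\begin{theorem}\label{thmD}
\begin{enumerate}
\item If there is a fermion or a planon, then $\fA(M,\theta)=W$.
\item We have $\fA(M,\theta)=0$ for finite data without fermions, and for the cubic code.
\item For $p=2$ there are data $(M,\theta_0)$ and $(M,\theta_1)$ with $\fA(M,\theta_0)=0$ and $\fA(M,\theta_1)=W$, such that no $g\neq1$ fixes a nonzero element of $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We may assume there is a planon and no fermion. By Theorem \ref{thmC}, the assertion does not depend on the frame. After choosing the frame and coarse-graining, we may assume that $x$ and $y$ fix the planon and that $M=M_0\oplus\tM$.

The form $b$ defines a nonsingular hermitian form on $\tM\otimes_Ak(t)$, preserved by $x$ and $y$. The subspace on which $x-1$ and $y-1$ are nilpotent is nonzero, and it is orthogonal to the other primary components. For $q$ a large power of $p$, it is the fixed space of $x^q$ and $y^q$. So $b$ is nondegenerate on the infinite-dimensional space of elements of $\tM$ fixed by $x^q$ and $y^q$. This space contains nonsingular subspaces of arbitrarily large dimension, and hence a copy of any given nonsingular quadratic space $V$.

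For $n$ a large multiple of $q$, the spaces $t^{nj}V$ are mutually orthogonal. Their sum is a $G^n$-stable orthogonal summand of $M$. Let $f$ be $t^n$ on this summand and the identity on its complement. The space defining $w(f)$ has one more copy of $V$ than the space defining $w(1)=0$. Thus $w(f)=[V]$.

(2) The finite case was noted above. For the cubic code we use the following observation. Suppose $M_0=0$ and $M=M'\oplus M''$, where $\theta$ vanishes on each summand. Suppose also that the supports of $M'$ and $M''$ have no common curve after any coarse-graining. Then every virtual automorphism preserves both summands. The space \eqref{defw} is a sum of two totally singular subspaces, so $\fA(M,\theta)=0$.

To compare supports, attach to a curve the set of rays $\mathbb{R}_{>0}v$, where $v$ runs over its places at infinity. This set is unchanged by coarse-graining.

The cubic code is a CSS code with $p=2$. In its usual coordinates $X,Y,Z$,
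\[
M'=R/(1+X+Y+Z,\ 1+XY+YZ+ZX),
\]
and $M''$ is the twist of $M'$ by inversion. The support of $M'$ is the union of the two conjugate lines $(1+s,1+\zeta s,1+\zeta^2s)$ with $\zeta\in\mathbb{F}_4\setminus\mathbb{F}_2$. Their rays are spanned by the three coordinate vectors and $(-1,-1,-1)$. The rays for $M''$ are the opposite ones, so the observation applies.

(3) We use a fractal model of the kind introduced in \cite{Yo}. Let a basis $X,Y,Z$ of $G$ act by the irreducible polynomials $1+s$, $1+s+s^2$ and $1+s+s^3$ on $S=\mathbb{F}_2[s][(XYZ)^{-1}]$. Then $x=X$, $y=Y$, $t=XYZ$ is a frame. Put
\[
M=S\oplus S^\dagger,\qquad\theta_0(m,\lambda)=\lambda(m).
\]
Since $G$ embeds in $S^\times$, no $g\neq1$ fixes a nonzero element. The rays for $S$ are spanned by the coordinate vectors and $(-1,-2,-3)$, and those for $S^\dagger$ are opposite. So $\fA(M,\theta_0)=0$ as in (2).

For even $N$, the polynomial $t^{N+1}-1$ has a simple zero at $s=0$, the only point where $X=Y=Z=1$. Hence $M/(t^{N+1}-1)M$, with the form induced by $\theta_0$, is the orthogonal sum of a hyperbolic plane $k\oplus k$ with trivial action and a hyperbolic space. Take $N=0$ and let $\epsilon,\epsilon':M\to k$ be the two coordinates of this plane. They are $G$-invariant, so for every even $N$ they are the coordinates of the plane and vanish on its complement. Put $\theta_1=\theta_0+\epsilon+\epsilon'$. This has the same polar form as $\theta_0$, and it makes the plane anisotropic. Thus $w(t)\neq0$ for $\theta_1$.
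\end{proof}

\appendix

\section{Lifting isomorphisms of data}

Here we prove Proposition \ref{lift}.

\subsection{Lemmas on forms}

\begin{lemma}\label{alg}
\begin{enumerate}
\item On a free module, every alternating form is $\beta-\beta^\top$ for some form $\beta$. Every invariant quadratic form whose polarization is a form equals $a\mapsto\beta(a,a)$ for some form $\beta$.
\item If $X\subset Y$ and $Y/X$ has codimension at least two, then $Y^*=X^*$. Hence forms on $X$ extend uniquely to $Y$.
\item If $X\subset Y$ and $U$ is finite, every homomorphism $X\to U$ extends to $Y$ after coarse-graining. In particular, after coarse-graining, a finite submodule splits off, and a homomorphism from a torsion-free module to a finite one factors through a free module.
\item If a Pauli module $P$ has an isotropic direct summand $\Lambda$ of half its rank, then $P\simeq\Lambda\oplus\Lambda^*$ is standard.
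\end{enumerate}
\end{lemma}

\begin{proof}
(1) Order the $k$-basis $\{ge_i\}$ in a $G$-invariant way, and take $\beta$ upper triangular.

(2) We have $E^0(Y/X)=E^1(Y/X)=0$.

(3) We may assume $IU=0$. By Artin--Rees, $X\cap I^qY\subset IX$ for some power $q$ of $p$. So the map is defined on the image of $X$ in $Y/I^qY$. Extend it $k$-linearly, and note that $G^q$ acts trivially on $Y/I^qY$.

(4) The map $P\to\Lambda^*$ is onto with kernel $\Lambda$. Choose a section $s$ and write $\omega(s\cdot,s\cdot)=\beta-\beta^\top$. Define $h:\Lambda^*\to\Lambda$ by $\xi(h\xi')=\beta(\xi,\xi')$. Then $s-h$ has isotropic image.
\end{proof}

\begin{lemma}\label{shear}
\begin{enumerate}
\item Let $P$ be free with an alternating form, and let $L=L^\perp$ be a reflexive submodule. If the cokernel of $P\to L^*$ has codimension at least two, then $(P,L)$ is a code.
\item Let $(P,L)$ be a code and $\beta$ a form on $L^*$. Adding $(\beta-\beta^\top)(\partial\cdot,\partial\cdot)$ to $\omega$ gives an isomorphic code, by a map inducing the identity on $M$.
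\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $(P/L)^*=L^{**}=L$. So $P\to P^*$ is injective, and its cokernel embeds in that of $P\to L^*$. A square matrix whose cokernel has codimension at least two is invertible.

(2) Define $h:L^*\to L$ by $v(hv')=\beta(v,v')$, and use the map $a\mapsto a+h\partial a$.
\end{proof}

\subsection{The case $M_0=0$}

In this subsection $D\in\{2,3\}$ and $M$ is free over $A$. Let $(K_\bullet,\dd)$ be the cellular chain complex of the square tiling of the plane, with coefficients in $M$. The group $G$ acts diagonally, with $t$ acting trivially on the plane. This is a free resolution of $M$. Its dual is the complex of finitely supported cochains with values in $M^\dagger$. Summing over all squares therefore gives a natural isomorphism $E^2(M)\simeq M^\dagger$.

Let $\gamma_1,\gamma_2,\gamma_3$ be the eastern, northern and western rays, oriented towards the origin.

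For a code with $M_0=0$, the sequence \eqref{seq} is another free resolution of $M$. Dualizing it gives an isomorphism $\rho:M\to E^2(M)\simeq M^\dagger$.

\begin{lemma}\label{braid}
We have $\rho(m')(m)=-b(m,m')$. In particular, $(M,\theta)$ is a datum.
\end{lemma}

\begin{proof}
Let $\phi_\bullet$ be a chain map from $K_\bullet$ to \eqref{seq} lifting the identity. Then $s_i=\phi_1(m\gamma_i)$ and $s_i'=\phi_1(m'\gamma_i)$ are strings for lifts $v,v'\in L^*$ of $m,m'$. We have
\[
\rho(m')(m)=\sum_{\square}v'(\phi_2(m\square)),\qquad b(m,m')=\sum_i\omega(s_i',s_{i+1}-s_{i-1}).
\]
Since $M$ is finitely generated over $A$, any pairing between the $K_i$ vanishes on cells that are far apart, uniformly in the coefficients. We may therefore cut off the rays at the boundary of a large square.

Let $S_i$ be the sector of this square that lies between $\gamma_{i+1}$ and $\gamma_{i-1}$ and does not contain $\gamma_i$. Then $\dd S_i=\gamma_{i-1}-\gamma_{i+1}$ up to an arc far from $\gamma_i$, and the outer end of $\gamma_i$ is far from $S_i$. So the $i$-th term of $b(m,m')$ equals $-v'(\phi_2(mS_i))$. The three sectors fill the square.
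\end{proof}

\begin{lemma}\label{pure}
Every isomorphism between the data of two codes with $M_0=0$ is induced by an isomorphism of the codes, after adding ancillas.
\end{lemma}

\begin{proof}
An ancilla adds to $L^*$ a free summand mapping to zero in $M$. So by Schanuel's lemma we may lift the given map to an isomorphism $L^*\to L'^*$. Use it to identify $L$, $Q$ and $M$ for the two codes.

Since $L$ is free, the class of $P$ in $\mathrm{Ext}^1(Q,L)=\mathrm{Ext}^2(M,L)$ is determined by the connecting map $L^*\to E^2(M)$, that is, by $\rho$. By Lemma \ref{braid}, the classes of $P$ and $P'$ agree. So we may identify $P=P'$ compatibly with \eqref{seq}.

Now $\omega'-\omega=\delta(\partial\cdot,\partial\cdot)$ for a form $\delta$ on $Q$. It extends to a skew-symmetric form on $L^*$ by Lemma \ref{alg}(2). For $v\in L^*$ we have $2\delta(v,v)=0$ and $3\delta(v,v)=\theta'(v)-\theta(v)=0$. So $\delta$ is alternating, and Lemmas \ref{alg}(1) and \ref{shear}(2) finish the proof.
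\end{proof}

The next construction is a twisted version of the algebra of short strings of an abelian anyon theory (compare \cite{Ell}). The ordering of the edges at a vertex follows Fock and Rosly \cite{FR}.

\begin{lemma}\label{model}
Every datum with $M_0=0$ comes from a code.
\end{lemma}

\begin{proof}
For $c\in K_1$ and a vertex $u$, let $c_{u,1},\dots,c_{u,4}$ be the contributions to $(\dd c)_u$ of the eastern, northern, western and southern edges at $u$. Put
\[
J(c,c')=\sum_u\sum_{i<j}b(c_{u,i},c'_{u,j})+\sum_{\text{edges }e}b(c_e,c'_e).
\]
Then $J(c,c)=\sum_u\theta((\dd c)_u)$. By Lemma \ref{alg}(1), there is a form $\beta$ on $K_0$ with $\beta(z,z)=\sum_u\theta(z_u)$. So $\omega=J-\beta(\dd\cdot,\dd\cdot)$ is alternating on $P=K_1$. Let $L=\dd K_2$.

Adding the terms at the four corners of a square gives
\[
\omega(\dd(m\square),c')=b(m,(\dd c')_u),
\]
where $u$ is the north-western corner. This identifies $L^*$ with $K_0$ so that $\partial=\dd$. Hence $L=L^\perp$, and by Lemma \ref{shear}(1) we have a code with excitation module $M$. The strings $m\gamma_i$ give the value $2b(m,m)-3\theta(m)=\theta(m)$, as required.
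\end{proof}

\subsection{Splitting off $M_0$}

\begin{proof}[Proof of Proposition \ref{lift}(3)]
Choose a free module $F$ mapping onto $M_1$, and lift this map to $L^*$. After adding an ancilla, we may assume that $F$ is a direct summand of $L^*$. Let $L_0\subset L$ be the annihilator of $F$, and put $Q_1=F\cap Q$ and $P_1=\partial^{-1}(Q_1)/L_0$. The form $\omega$ descends to $P_1$, and we have an exact sequence
\[
0\to F^*\to P_1\to Q_1\to0 .
\]

We claim that $P_1$ is projective. Since $M_1$ has no nonzero finite submodule, $Q_1$ has projective dimension at most one. So it suffices to show that the connecting map $F\to E^1(Q_1)$ is onto. This map is the composite
\[
F\to M=E^1(Q)\to E^1(Q_1)\simeq M_1^\dagger .
\]
The second arrow kills $M_0$, since its target is free over $A$. So it suffices to show that the second arrow is onto. Its cokernel is the kernel of the surjection $E^2(Q/Q_1)\to E^2(Q)$. The sequence $0\to Q/Q_1\to L^*/F\to M_0\to0$ and Lemma \ref{basic} show that both groups have order $|M_0|$. This proves the claim.

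By Lemma \ref{shear}(1), $(P_1,F^*)$ is a code. Embed $P_1$ in $\partial^{-1}(Q_1)$ by a section. Then $P=P_1^\perp\oplus P_1$ and $L=L_0\oplus F^*$, with $L_0\subset P_1^\perp$. The second summand has excitation module $M_1$. That of the first is a finite complement of $M_1$, hence is $M_0$.
\end{proof}

\subsection{The case $M=M_0$}

Let $D=3$, and let $U$ be a finite-dimensional space with trivial action. Now let $(K_\bullet,\dd)$ be the cubical chain complex of $\mathbb{R}^3$ with coefficients in $U$, and put $Z=\dd K_2\subset IK_1$. The module $Z$ is reflexive, and $K_1^*\to Z^*$ is onto because $E^2(U)=0$. The toric code
\[
\cT_U=(K_1\oplus K_1^*,\ Z\oplus\dd^*K_0^*)
\]
has datum $(U,0)$.

\begin{lemma}\label{boson}
Let a code have datum $(U,0)$, and suppose that $L^*\to U$ factors through a free module. Then, up to ancillas, the code is isomorphic to $\cT_U$ by a map inducing the identity of $U$.
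\end{lemma}

\begin{proof}
\emph{Step 1.} Lift the identity of $U$ to $\phi_0:K_0\to L^*$ and $\phi_1:K_1\to P$, with $\partial\phi_1=\phi_0\dd$. Then $\phi_1Z\subset L$. Extend the resulting pairing $K_0\times Z\to k$ to a pairing $\mu$ on $K_0\times K_1$. By Lemma \ref{alg}(2),
\[
\omega(\phi_1c,\phi_1c')=\mu(\dd c,c')-\mu(\dd c',c)+\delta(\dd c,\dd c')
\]
for a skew-symmetric form $\delta$ on $K_0$. Computing $\theta$ with strings from $K_1$ gives $3\delta(z,z)=0$ for $z\in K_0$. So $\delta$ is alternating, and by Lemma \ref{alg}(1) we may absorb it into $\mu$.

Add the ancillas $(K_0^*\oplus K_0,K_0^*)$ and $(K_1\oplus K_1^*,K_1)$. Give $\phi_1c$ the components $(-\mu(\cdot,c),\dd c)$ and $(c,0)$ in them, and adjust $\phi_0$ accordingly. Now $K_1$ is an isotropic submodule of $P$, the module $K_0$ is a direct summand of $L^*$ annihilating $Z$, and $L^*\to Z^*$ is onto.

\emph{Step 2.} The map $E^1(L)\to E^1(Z)$ is bijective, since both sides are naturally $E^3(U)$. Hence $E^i(L/Z)=0$ for all $i>0$, and $L/Z$ is free. So
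\[
L=Z\oplus L'\oplus\sigma(K_0^*),
\]
where $L'$ is free and annihilated by $K_0$, and $\sigma$ is a section of $L\to K_0^*$.

Let $\Lambda=K_1\oplus L'$. It has the same rank as $L$, and its image in $P$ is isotropic. The map $P\to L^*/K_0=(Z\oplus L')^*$ is onto, because $K_0\to U$ is. The kernel of $\Lambda^*\to(Z\oplus L')^*$ is $\dd^*K_0^*$, which is the image of $\sigma(K_0^*)$. So $P\to\Lambda^*$ is onto, and $P=\Lambda\oplus\Lambda^*$ by Lemma \ref{alg}(4). The summand $L'$ now splits off as an ancilla. What remains is
\[
P=K_1\oplus K_1^*,\qquad L=Z\oplus\{(h\xi,\dd^*\xi):\xi\in K_0^*\}
\]
for some $h:K_0^*\to K_1$. Since $L$ is isotropic, $\dd h$ is self-adjoint.

\emph{Step 3.} We have $L^*=Z^*\oplus K_0$. Every homomorphism $Z^*\to R$ has image in $I$, because $Z\subset IK_1$. By hypothesis, $Z^*$ therefore maps to zero in $U$. For $\eta\in K_1^*$, the syndrome of $(0,\eta)$ is $(\eta|_Z,\pm h^*\eta)$, so $h^*\eta\in IK_0$. Hence the matrix $\dd h$ has entries in $I^2$.

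It follows that $\dd h=\dd T\dd^*$ for a self-adjoint $T$. Indeed, the entries of $\dd$ generate $I$, so we can solve for the blocks of $T$ above the diagonal and take adjoints below it. A diagonal entry of $\dd h$ is an inversion-invariant element of $I$, hence a linear combination of elements $(g-1)(g^{-1}-1)$. Each of these is $\dd cc^*\dd^*$, where $\dd c=g-1$.

The isometry $(c,\eta)\mapsto(c-T\eta,\eta)$ fixes $K_1$ and carries $L$ to $Z\oplus\dd^*K_0^*$.
\end{proof}

Fermions are handled by twisting. Let $p=2$, and let $\epsilon:M\to k$ be an invariant linear function. By Lemma \ref{alg}(3), after coarse-graining there is a map $\lambda$ from $L^*$ to a based free module such that $\lambda v\cdot\lambda v=\epsilon(v)$. Here the dot product is taken in the $k$-basis $\{ge_i\}$. The form
\[
\omega(a,a')+\lambda\partial a\cdot\lambda\partial a'
\]
is alternating. By Lemma \ref{shear}(1) it defines a code with the same $L$ and $M$, and with quadratic form $\theta+\epsilon$. We call it the \emph{twist} by $\epsilon$.

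\begin{lemma}\label{twist}
The twist is independent of $\lambda$, up to a stable isomorphism inducing the identity on $M$.
\end{lemma}

\begin{proof}
Let $\lambda_i:L^*\to F_i$, for $i=1,2$, be two choices. Dualizing a presentation of $L$ gives an embedding of $L^*$ in a free module $F_3$ with torsion-free cokernel. Then the diagonal embedding in $F=F_1\oplus F_2\oplus F_3$ also has torsion-free cokernel.

Let $\delta$ be the sum of the dot products of $F_1$ and $F_2$. The linear function $a\mapsto\delta(a,a)$ on $F$ vanishes on $L^*$. By Lemma \ref{alg}(3), after coarse-graining it equals $\nu a\cdot\nu a$ for a map $\nu$ from $F/L^*$ to a based free module. The form $\delta(a,a')+\nu a\cdot\nu a'$ on $F$ is alternating, so it equals $\beta-\beta^\top$. It agrees with $\delta$ on $L^*$, and Lemma \ref{shear}(2) applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{lift}(1) and (2)]
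For $D=2$ these are Lemmas \ref{braid}, \ref{pure} and \ref{model}. Let $D=3$. By Lemma \ref{alg}(3), we may assume that $M=M_0\oplus M_1$ with trivial action on $M_0$.

For (1), the pair of a code is a datum by part (3) and Lemma \ref{braid}. Conversely, given a datum, realize $M_1$ by Lemma \ref{model}, and realize $M_0$ by $\cT_{M_0}$ or its twist by $\theta|_{M_0}$.

For (2), transport $M_1$ by the given virtual isomorphism, and split both codes by part (3). Lemma \ref{pure} treats the summands with module $M_1$, so we may assume $M=M_0$. If $\theta=0$, then Lemma \ref{boson} applies to both codes after a common coarse-graining, by Lemma \ref{alg}(3). Otherwise $p=2$ and $\theta$ is linear. Twist both codes by $\theta$, apply the case $\theta=0$, and twist back using Lemma \ref{twist}.
\end{proof}

\end{document}
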